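\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}{Proposition}[section]
\newtheorem{COROL}{Corollary}[section]
\newtheorem{LEMME}{Lemma}[section]
\newtheorem{REM}{Remark}[section]
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cV{\mathcal V}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}

\title{Loss of memory in finite time for some time-homogeneous hypoelliptic diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that backward uniqueness fails for H\"ormander operators with smooth time-independent coefficients, even for Dirac initial data. On $\R^n$ or on any closed manifold of dimension $n\ge4$, we construct a diffusion satisfying the parabolic H\"ormander condition for which all starting points on a torus of codimension three give exactly the same law at time one. On a closed manifold the generalized eigenfunctions of its generator are therefore incomplete. The main step is a controllability lemma for Kolmogorov's equation which is uniform in the initial datum, and so allows one smooth perturbation to annihilate infinitely many solutions.
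\end{abstract}

\section{Introduction}

\subsection{Backward uniqueness and hypoellipticity}

Consider a diffusion with smooth time-independent coefficients on a closed manifold. Does its law at a time $T>0$ determine its initial law, or at least its starting point?

The answer is yes if the generator is elliptic, or if it is symmetric with respect to a smooth positive density. The semigroup is then analytic, so a solution which vanishes for $t\ge T$ vanishes for all $t>0$. For uniformly parabolic equations with time-dependent coefficients, backward uniqueness goes back to Lions and Malgrange \cite{LM60}. The counterexamples of Miller \cite{Mil74} and of Del Santo and Prizzi \cite{DP04} rely on coefficients which are irregular in time.

When the drift is needed to fulfil H\"ormander's bracket condition, the semigroup still has a smooth kernel, but in general it is not analytic. The results we know in this setting are positive and require a special structure. Wang and Zhang \cite{WZ12} proved backward uniqueness for a class of Kolmogorov operators by a Carleman inequality, and left more general Kolmogorov operators open in their Remark 1.2. Cao, Xu and Xu \cite{CXX26} recently treated coupled linear drifts, under analogous structural assumptions on the other coefficients. Izydorczyk, Oudjane, Russo and Tessitore \cite{IORT20} studied the question as a uniqueness problem for the Fokker--Planck equation with terminal condition. Their results include Ornstein--Uhlenbeck equations, and Dirac initial data over a short time interval. On the negative side, Bahouri \cite{Bah86} showed that unique continuation in space can fail for a sum of squares with a potential.

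To our knowledge, the question above has remained open for general hypoelliptic diffusions. We show that both of its forms have a negative answer.

Let us describe the mechanism. In coordinates moving with the free transport, Kolmogorov's equation reads
\begin{equation}\label{KOL}
\partial_su=(\partial_v+s\partial_y)^2u.
\end{equation}
The wave $e^{i(\xi y+\eta v)}$ is damped at rate $(\eta+s\xi)^2$. A wave of very high frequency can thus be almost undamped for a short while, and overtake a wave of lower frequency. A wave can be switched on or off by very small lower order terms while it is dominated by another one. Repeating this produces extinction in finite time. This way of gluing exponential solutions is classical: see Pli\'s \cite{Pli63}, \cite{Mil74}, and H\"ormander's development \cite{Hor75} of a construction of Cohen.

Gluing only gives one specially chosen solution of an equation with time-dependent coefficients. We need two more steps.

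First, we annihilate an \emph{arbitrary} solution with spectrum in a suitable coset of a sparse lattice, with bounds independent of that solution. We can then remove all the modes $e^{i\eta v}$, $\eta\ne0$, on disjoint intervals of summable lengths, whatever each removal does to the other modes. Treating frequencies on shrinking time intervals is familiar from Lebeau and Robbiano \cite{LR95}. Here the controls are coefficients, and the same ones must serve for all the modes.

Second, we turn $s$ into a space variable whose speed is positive and depends on an independent Brownian motion. This random clock makes the process time-homogeneous and gives it a smooth kernel, while preserving the exact cancellations.

\subsection{Setting and main results}

Let $M$ be $\R^n$ or a closed connected Riemannian manifold of dimension $n$, with Laplacian $\Delta$. We consider operators
\begin{equation}\label{GEN}
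L=\sum_{i=1}^mX_i^2+X_0,
\end{equation}
where the $X_i$ are smooth real vector fields, independent of time. On $\R^n$ we always have $L=\Delta$ outside a compact set. Let $\cV$ be the smallest $C^\infty(M)$-module of vector fields which contains $X_1,\dots,X_m$ and is stable under $[X_j,\cdot]$ for $0\le j\le m$. The parabolic H\"ormander condition is:
\begin{trivlist}
\item[\textbf{(H)}] The fields of $\cV$ span the tangent space at every point of $M$.
\end{trivlist}
The martingale problem for $L$ is well posed. We denote its semigroup by $P_t$, and the adjoint with respect to the volume by $P_t^*$. Under \textbf{(H)}, $P_t$ has a smooth density $p_t(z,z')$ for $t>0$, by H\"ormander's theorem \cite{Hor67}.

Set $\T=\R/2\pi\Z$. Fix a two-sided embedded hypersurface $\Sigma\subset M$ identified with $\T^{n-1}$, and let $\Gamma\subset\Sigma$ be the torus $\{0\}\times\{0\}\times\T^{n-3}$. Every ball of $M$ contains such a hypersurface.

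\begin{THM}\label{MAIN}
Let $n\ge4$, $T>0$, and let $O$ be a bounded neighbourhood of $\Sigma$. There is an operator \eqref{GEN}, satisfying \textbf{(H)} and equal to $\Delta$ outside $O$, with the following properties.
\begin{enumerate}
\item[(i)] For all $z,z'\in\Gamma$ and $t\ge T$, we have $p_t(z,\cdot)=p_t(z',\cdot)$.
\item[(ii)] The kernels of $P_T$ and of $P_T^*$ each contain an infinite-dimensional subspace of $C_c^\infty(M)$.
\end{enumerate}
\end{THM}

The operator we construct has two further properties.

\begin{COROL}\label{EIG}
If $M$ is closed, every generalized eigenfunction of $L$ is constant on $\Gamma$. The closed span of the generalized eigenfunctions has infinite codimension in $L^2(M)$.
\end{COROL}

\begin{COROL}\label{EQUI}
Suppose that $M$ is closed and $M\setminus\Sigma$ is connected, as for a coordinate hypersurface of $\T^n$. Then the diffusion has a unique invariant probability, with a smooth positive density $\pi$. There is a smooth positive probability density $f\neq\pi$ such that $P_t^*f=\pi$ for all $t\ge T$.
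\end{COROL}

\begin{REM}
The construction does not cover dimensions $n\le 3$, real analytic coefficients, or fields $X_1,\dots,X_m$ which are bracket generating by themselves. Nor does it decide backward uniqueness for the classical Kramers operator.
\end{REM}

\section{A time-inhomogeneous diffusion which forgets its starting point}

We use the following standard facts about equations $\partial_su=\sum_iV_i^2u+Bu+cu$, where the vector fields $V_i,B$ and the function $c$ are real, smooth and periodic in space. For an initial datum in $C_b^\infty$ there is a unique bounded smooth solution on every compact time interval. It is given by the Feynman--Kac formula, so it is positive if the datum is, and it obeys the maximum principle. See \cite{SV79,Kun90}. No ellipticity is required.

\subsection{Annihilation of one solution}

Put $Y_t=\partial_v+t\partial_y$. For $\alpha\in\R$, let $\cB_\alpha=e^{i\alpha v}C^\infty(\T^2;\mathbb C)$, viewed as a space of functions of $(y,v)\in\R^2$. This space is preserved by the equation
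\begin{equation}\label{CONTROL}
\partial_tu=NY_t^2u+\beta Y_tu+cu
\end{equation}
when $\beta,c\in C^\infty(\R\times\T^2)$. The next lemma is proved in Appendix \ref{APP}.

\begin{LEMME}\label{KILL}
There are constants $N_0\ge1$, $\kappa>0$ and $(C_m)_{m\ge0}$ with the following property. For every $N\ge N_0$, $\alpha\in[\frac1{16},\frac14]$ and $g\in\cB_\alpha$, there are real $\beta,c\in C^\infty(\R\times\T^2)$, vanishing for $t\notin[0,5]$, such that
\[
\|\beta\|_{C^m}+\|c\|_{C^m}\le C_me^{-\kappa N}\qquad\text{for all }m\ge0,
\]
and the solution of \eqref{CONTROL} with $u(0)=g$ vanishes for $t\ge5$.
\end{LEMME}

The norms include time derivatives. The coefficients depend on $g$, but their bounds do not.

\subsection{Annihilation of all the modes in one variable}

From now on $D=N_0$.

\begin{PROP}\label{ALL}
There are real $\beta,c\in C^\infty(\R\times\T^2)$, vanishing for $s\notin[0,1]$, such that for every $\eta\in\Z\setminus\{0\}$ the solution of
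\begin{equation}\label{EQALL}
\partial_su=DY_s^2u+\beta Y_su+cu,\qquad u(0,y,v)=e^{i\eta v},
\end{equation}
satisfies $u(1)=0$.
\end{PROP}

\begin{proof}
Since the coefficients are real, it suffices to treat $\eta\ge1$. For $j\ge1$ set
\[
K_j=4^{j+1},\qquad R_j=32^{j+1},\qquad \tau_j=8^{-j-1},\qquad \Lambda_j=R_j\Z\times K_j\Z.
\]
Then $R_j\tau_j=K_j$ and $\Lambda_{j+1}\subset\Lambda_j$. Say that $\eta$ has level $j$ if $4^{j-1}\le\eta<4^j$, and in that case define
\[
s_\eta=2^{-j}+\eta\,8^{-j},\qquad I_\eta=[s_\eta,s_\eta+8\tau_j]\subset[2^{-j},2^{1-j}].
\]
These intervals have disjoint interiors, and those of higher level come earlier.

Fix an integer $\bar\eta$. We define the coefficients on the intervals $I_\eta$, $1\le\eta\le\bar\eta$, in chronological order, and set them to zero elsewhere. On an interval of level $j$, their spatial Fourier spectrum will lie in $\Lambda_j$.

Suppose that we have reached $I_\eta$, of level $j$. All the coefficients chosen so far have spectrum in $\Lambda_j$. At time $s_\eta$, the solution $u_\eta$ of \eqref{EQALL} therefore has spectrum in $(0,\eta)+\Lambda_j$. Introduce the variables
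\[
t=(s-s_\eta)/\tau_j,\qquad y'=R_j(y-s_\eta v),\qquad v'=K_jv.
\]
As $s_\eta/\tau_j$ is an integer, $R_js_\eta\in K_j\Z$. Hence the functions with spectrum in $\Lambda_j$ are exactly the $2\pi$-periodic functions of $(y',v')$. In the new variables,
\[
u_\eta(s_\eta)\in\cB_\alpha,\qquad \alpha=\eta/K_j\in[\tfrac1{16},\tfrac14),\qquad Y_s=K_j(\partial_{v'}+t\partial_{y'}).
\]
The equation takes the form \eqref{CONTROL}, with $N=DK_j^2\tau_j=D2^{j+1}$ and with coefficients $\tau_jK_j\beta$ and $\tau_jc$.

Lemma \ref{KILL} now gives $\beta,c$, supported in $I_\eta$ and with spectrum in $\Lambda_j$, for which $u_\eta$ vanishes at the end of $I_\eta$. It then stays zero whatever the later choices. In the original variables these coefficients satisfy
\begin{equation}\label{UNIF}
\|\beta\|_{C^m}+\|c\|_{C^m}\le C'_m\,32^{(j+1)(m+1)}\exp(-\kappa2^{j+1}).
\end{equation}

We obtain smooth coefficients $(\beta_{\bar\eta},c_{\bar\eta})$ which annihilate the modes $1,\dots,\bar\eta$. The right-hand side of \eqref{UNIF} is bounded in $j$, and the intervals do not overlap. These coefficients are thus bounded in every $C^m$, uniformly in $\bar\eta$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^\infty$ to some $(\beta,c)$.

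Fix $\eta$ and let $u$ solve \eqref{EQALL} with the limiting coefficients. It solves the equation with coefficients $(\beta_{\bar\eta},c_{\bar\eta})$ up to the source $(\beta-\beta_{\bar\eta})Y_su+(c-c_{\bar\eta})u$, which tends to zero uniformly along the subsequence. The maximum principle gives $u(1)=0$.
\end{proof}

We next join this equation to the heat equation at both ends. Choose $\gamma\in C_c^\infty(-1,2)$ with $\gamma(s)=s$ on $[0,1]$. Choose a smooth $\nu\ge0$ with zero set $[0,1]$ and $1-\nu\in C_c^\infty(-1,2)$. Note that $\nu^2+(\gamma')^2>0$ everywhere.

\begin{LEMME}\label{BLOCK}
There are real $\beta,c\in C_c^\infty((-1,2)\times\T^2)$ such that, between the times $-1$ and $2$, the equation
\begin{equation}\label{EQBLOCK}
\partial_su=D(\partial_v+\gamma\partial_y)^2u+D\nu^2\partial_y^2u+\beta(\partial_v+\gamma\partial_y)u+cu
\end{equation}
sends every smooth function of $v$ alone to its mean value.
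\end{LEMME}

\begin{proof}
Start with the coefficients of Proposition \ref{ALL}. On $[-1,0]$ the mode $e^{i\eta v}$ is multiplied by a constant, so it vanishes from time $1$ on if $\eta\ne0$.

Let $u>0$ be the solution with $u(-1)=1$. Take a smooth $\chi(s)$ which increases from $0$ to $1$ within a compact subset of $(1,2)$, and set $\tilde u=(1-\chi)u+\chi>0$. Redefine $c=\chi'(1-u)/\tilde u$ on $(1,2)$. Then $\tilde u$ solves the new equation, and $\tilde u(-1)=\tilde u(2)=1$. The claim follows by Fourier expansion.
\end{proof}

\subsection{Several variables and Markov normalization}

Let $k=n-3\ge1$ and write $x=(y,v_1,\dots,v_k)\in\T^{k+1}$. We consider fields
\begin{equation}\label{FIELDS}
V_0(s)=\sqrt D\,\nu(s)\partial_y,\qquad V_i(s)=\sqrt D\,(\partial_{v_i}+\gamma_i(s)\partial_y),\quad 1\le i\le k,
\end{equation}
where $\nu,\gamma_1,\dots,\gamma_k$ now denote smooth functions such that
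\begin{equation}\label{SPAN}
\nu^2+\sum_{i=1}^k(\gamma_i')^2>0.
\end{equation}

\begin{PROP}\label{MARKOV}
There are $S>1$, fields \eqref{FIELDS} satisfying \eqref{SPAN}, and smooth real functions $b_i$ on $[-1,2S+1]\times\T^{k+1}$ such that the generators
\[
\cG_s=\sum_{i=0}^kV_i(s)^2+B(s),\qquad B(s)=\sum_{i=0}^kb_i(s,x)V_i(s),
\]
and their transition probabilities $Q_{s,s'}(x,dx')$ have the following properties.
\begin{enumerate}
\item[(a)] The law $Q_{0,S}(x,\cdot)$ is the same for all $x\in\{0\}\times\T^k$. For these $x$, $Q_{0,s}(x,\cdot)$ has a density which is smooth on $(0,S]\times\T^{k+1}$.
\item[(b)] There is a smooth real solution $\varphi$ of $(\partial_s+\cG_s)\varphi=0$ on $(-1,2S)\times\T^{k+1}$ which vanishes for $s\le S$, and such that $\varphi(s,\cdot)\not\equiv0$ for all $s$ close to $2S$.
\end{enumerate}
\end{PROP}

\begin{proof}
Set $S=3k+2$. We first define on $[0,S]$ operators $\cH_s=\sum_i(V_i^2+\beta_iV_i)+c$.

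Let $\theta_s$ be the heat kernel of $D\partial_y^2$ on $\T$. Let $\chi(s)$ increase smoothly from $0$ to $1$ within a compact subset of $(\frac12,1)$. On $[0,1]$ take
\[
\cH_s=D\Delta_x+\frac{\chi'(s)(1-\theta_s(y))}{(1-\chi(s))\theta_s(y)+\chi(s)}.
\]
On $[3i-2,3i+1]$, $1\le i\le k$, take the operator of \eqref{EQBLOCK} in the variables $(y,v_i)$, translated in time, and add $D\sum_{l\ne i}\partial_{v_l}^2$. On $[S-1,S]$ take $D\Delta_x$. All the pieces equal $D\Delta_x$ near their endpoints. The coefficients are therefore smooth, and \eqref{SPAN} holds.

For $x=(0,a_1,\dots,a_k)$, let $u^x$ solve $\partial_su=\cH_su$ with $u(0)=\delta_x$. For $0<s\le1$,
\[
u^x(s)=\big[(1-\chi(s))\theta_s(y)+\chi(s)\big]\prod_{i=1}^k\theta_s(v_i-a_i).
\]
At time $1$ this is independent of $y$. By Lemma \ref{BLOCK}, the $i$th of the following intervals replaces the $i$th factor by its mean $(2\pi)^{-1}$, while the other factors follow the heat equation. Thus
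\begin{equation}\label{CONST}
u^x(s)=(2\pi)^{-k},\qquad s\in[S-1,S],\quad x\in\{0\}\times\T^k.
\end{equation}

Define $\cA_s=\cH_s^*$ on $[0,S]$, $\cA_s=\cH_{2S-s}$ on $[S,2S]$, and $\cA_s=D\Delta_x$ elsewhere. Extend the fields $V_i$ accordingly. They are divergence free, so $\cA_s=\sum_i(V_i^2+\tilde\beta_iV_i)+\tilde c$ with smooth coefficients.

We remove $\tilde c$ by Doob's transform. Let $q>0$ solve $(\partial_s+\cA_s)q=0$ with $q(2S+1)=1$, and set $b_i=\tilde\beta_i+2V_i\log q$. For every smooth $\psi$,
\begin{equation}\label{DOOB}
(\partial_s+\cG_s)\psi=q^{-1}(\partial_s+\cA_s)(q\psi).
\end{equation}
Consequently, for $0<s\le S$, $Q_{0,s}(x,\cdot)$ has density $q(s,\cdot)u^x(s,\cdot)/q(0,x)$. By \eqref{CONST}, at time $S$ all these probability densities are proportional to $q(S,\cdot)$. They are therefore equal, which proves (a).

For (b), choose $x\ne x'$ in $\{0\}\times\T^k$ and set $\varphi(s)=(u^x-u^{x'})(2S-s)/q(s)$ on $[S,2S)$. This is a solution by \eqref{DOOB}. It vanishes on $[S,S+1]$ by \eqref{CONST}, so it extends by zero to $s\le S$. It is non-zero near $2S$ because $\delta_x\ne\delta_{x'}$.
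\end{proof}

\section{Proof of Theorem \ref{MAIN} and of its corollaries}

\subsection{The operator}

Identify a tubular neighbourhood of $\Sigma$ contained in $O$ with
\[
\Omega=\T\times(-1,2S+1)\times\T^{k+1}\ni(w,s,x),
\]
in such a way that $\Sigma=\{s=0\}$ and $\Gamma=\{w=0,\ s=0,\ y=0\}$. Let $\cC=\{0\le s\le2S\}$, and set
\begin{equation}\label{MODEL}
h(w)=\frac{2S}{T}(2+\cos w),\qquad L_0=\partial_w^2+h(w)(\partial_s+\cG_s).
\end{equation}
The operator $L_0$ has the form \eqref{GEN} on $\Omega$. Its noise fields are $\partial_w$ and the $\sqrt h\,V_i$, and its drift is $X=h(\partial_s+B)$.

Let us check \textbf{(H)} for $L_0$. The module $\cV$ contains $\partial_w$ and the $V_i$, hence also $B$. We have
\[
[\partial_w,X]=h'(\partial_s+B),\qquad[\partial_w,[\partial_w,X]]=h''(\partial_s+B).
\]
Since $(h')^2+(h'')^2>0$, it follows that $\partial_s\in\cV$. The $V_i$ commute with each other, so
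\[
[X,V_i]=h\Big(V_i'(s)-\sum_l(V_ib_l)V_l\Big).
\]
Thus $\gamma_i'\partial_y\in\cV$ for $i\geq1$. As $\nu\partial_y\in\cV$ too, \eqref{SPAN} gives $\partial_y\in\cV$, and then $\partial_{v_i}\in\cV$.

We now extend $L_0$ to $M$. Write $\Delta=\sum_{j\ge1}F_j^2+F_0$ with finitely many smooth fields. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\cC$. Choose a smooth $\rho\ge0$ on $M$ with zero set $\cC$, equal to $1$ outside a compact subset of $\Omega$. Let $L$ have the noise fields
\[
\chi\partial_w,\qquad\chi\sqrt h\,V_i\quad(0\le i\le k),\qquad\rho F_j\quad(j\ge1),
\]
and the drift $\chi X+\rho F_0$. Then $L=\Delta$ outside $O$, and $L$ is elliptic outside $\cC$. The function $\rho$ vanishes to infinite order on $\cC$, so there the operator and all its brackets agree with those of $L_0$. Hence \textbf{(H)} holds on $M$.

\subsection{Merging of the laws}

Fix $(w,s,x)\in\cC$. Let $W$ be the diffusion on $\T$ with generator $\partial_w^2$ started at $w$, and put
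\[
A_t=s+\int_0^th(W_r)\,dr,\qquad\zeta=\inf\{t\ge0:A_t=2S\}.
\]
Since $h\ge2S/T$, we have $\zeta\le T$. Let $(Z_r)_{s\le r\le2S}$ be a diffusion with generators $\cG_r$ and $Z_s=x$, independent of $W$.

The Brownian motions driving $Z$, read at time $A_t$, are martingales with bracket $\int_0^th(W_r)dr$, orthogonal to $W$. By It\^o's formula, $(W_t,A_t,Z_{A_t})$ solves the martingale problem for $L_0$ up to time $\zeta$. Until then it stays in $\cC$, where $L=L_0$. By well-posedness, it has the law of the $L$-diffusion stopped on reaching $\{s=2S\}$.

The pair $(\zeta,W_\zeta)$ is independent of $Z_{2S}$. For $t\ge T$ and bounded measurable $F$, the strong Markov property therefore gives
\begin{equation}\label{FACTOR}
P_tF(w,s,x)=\int_{\T^{k+1}}Q_{s,2S}(x,dx')\;\E_{w,s}\big[(P_{t-\zeta}F)(W_\zeta,2S,x')\big].
\end{equation}
The expectation does not depend on $x$. Take $w=s=0$ and write $Q_{0,2S}=Q_{0,S}Q_{S,2S}$. Proposition \ref{MARKOV}(a) then yields (i).

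\subsection{The two kernels}

Choose $x_1\ne x_2$ in $\{0\}\times\T^k$, and let $d(s,\cdot)$ be the density of $Q_{0,s}(x_1,\cdot)-Q_{0,s}(x_2,\cdot)$. It is smooth, and it is non-zero for $s$ in some interval $(0,\delta)$. By the Chapman--Kolmogorov equation and Proposition \ref{MARKOV}(a),
\[
\int d(s,x)\,Q_{s,2S}(x,\cdot)\,dx=0.
\]
For any $m\in C_c^\infty(\T\times(0,\delta))$, integration of \eqref{FACTOR} gives
\[
\int m(w,s)\,d(s,x)\,P_TF(w,s,x)\,dw\,ds\,dx=0
\]
for all $F$. The density of $m\,d\;dw\,ds\,dx$ with respect to the volume of $M$ thus belongs to $\ker P_T^*$. As $m$ varies, these densities form an infinite-dimensional subspace of $C_c^\infty(M)$.

Next let $\varphi$ be as in Proposition \ref{MARKOV}(b), and decrease $\delta$ so that $\varphi(s,\cdot)\not\equiv0$ on $(2S-\delta,2S)$. For $m\in C_c^\infty(\T\times(2S-\delta,2S))$ set
\[
m_t(w,s)=\E_{w,s}[m(W_t,A_t)],\qquad U(t,w,s,x)=m_t(w,s)\varphi(s,x).
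\]
Since $A$ increases and $\varphi=0$ for $s\le S$, the functions $U(t)$ are supported in a fixed compact subset of the interior of $\cC$. They extend smoothly by zero to $M$. As $\varphi$ does not depend on $w$ and $m_t$ does not depend on $x$,
\[
LU=(\partial_w^2m_t+h\partial_sm_t)\varphi+h\,m_t(\partial_s+\cG_s)\varphi=\partial_tU.
\]
By It\^o's formula, $U(t)=P_t(m\varphi)$. For $s\ge S$ we have $A_T\ge3S$, so $m_T=0$ there. Hence $P_T(m\varphi)=0$, which completes the proof of (ii). \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{EIG}]
Suppose $(L-\lambda)^j\phi=0$. By hypoellipticity $\phi$ is smooth. It lies in a finite-dimensional $L$-invariant space of smooth functions, on which $P_T=e^{TL}$ is invertible. Thus $\phi=P_T\psi$ for some smooth $\psi$. By (i), $\phi$ is constant on $\Gamma$. It is also orthogonal to $\ker P_T^*$, which is infinite-dimensional by (ii).
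\end{proof}

\begin{proof}[Proof of Corollary \ref{EQUI}]
An invariant probability exists by compactness. By hypoellipticity, any such probability has a smooth density $\pi\ge0$ with $L^*\pi=0$. Write $L^*=\hat L+c_0$, where $\hat L$ generates a diffusion $\hat Z$ and $c_0$ is a smooth function. Then
\[
\pi(z)=\E_z\Big[\pi(\hat Z_t)\exp\int_0^tc_0(\hat Z_r)\,dr\Big].
\]
Suppose $\pi(z)=0$. Then $\pi$ vanishes along almost every path of $\hat Z$ started at $z$. While $\hat Z$ stays in $\cC$, its coordinate $s$ decreases at speed $h\ge2S/T$. So $\hat Z$ leaves $\cC$, and $\pi$ has a zero in $M\setminus\cC$.

This set is diffeomorphic to $M\setminus\Sigma$, hence connected, and $L^*$ is elliptic on it. By the strong maximum principle, $\pi=0$ on $M\setminus\cC$. The stationary process would then stay in $\cC$ forever, which is impossible because $s$ increases there at speed $h$. Hence $\pi>0$.

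If there were two invariant probability densities, the positive part of their difference would be a non-zero invariant density with a zero. This proves uniqueness.

Finally, take a real smooth $f_0\ne0$ in $\ker P_T^*$. It has integral zero since $P_T1=1$. Then $f=\pi+\varepsilon f_0$ has the required properties for small $\varepsilon>0$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{KILL}}\label{APP}

In this appendix $x=(y,v)$, and all constants are independent of $N\ge1$, $\alpha$ and $g$. We may assume $g\ne0$. Expand $u\in\cB_\alpha$ as $u=e^{i\alpha v}\sum_{p\in\Z^2}u_pe^{ip\cdot x}$, and for $p=(\xi,\eta)$ set
\[
\omega_p(t)=\alpha+\eta+t\xi.
\]
We call \emph{free} a solution of \eqref{CONTROL} with $\beta=c=0$. A \emph{wave} of index $p$ is a free solution of the form
\[
E(t,x)=a\exp\Big(i\alpha v+ip\cdot x-N\int_0^t\omega_p^2\Big),\qquad a\in\mathbb C\setminus\{0\}.
\]
It satisfies $Y_tE=i\omega_pE$, and its modulus is a non-increasing function of $t$ alone.

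Over intervals of length at least one, the index $0$ is the least damped. Precisely, if $I\subset[0,3]$ is an interval with $|I|\ge1$, then
\begin{equation}\label{GAP}
\int_I(\omega_p^2-\alpha^2)\,dt\ge2\varepsilon|p|^2,\qquad\varepsilon:=1/1600.
\end{equation}
To see this, let $p\ne0$ and let $\bar t$ be the midpoint of $I$. The mean of $\omega_p^2$ on $I$ is $\mu=\omega_p(\bar t)^2+|I|^2\xi^2/12$. It is at least $1/12$ if $\xi\ne0$, and at least $9/16$ if $\xi=0$. As $\alpha^2\le1/16$, we get $\mu-\alpha^2\ge\mu/4$. Moreover $\xi^2\le12\mu$ and $|\eta|\le\sqrt\mu+\frac14+3|\xi|\le13\sqrt\mu$. So $|p|^2\le200\mu$, and \eqref{GAP} follows.

\medskip
\noindent\textbf{Step 1. Making the wave of index $0$ dominant.}
Use the norm
\[
\|u\|=\sup_p|u_p|e^{-\varepsilon N|p|}.
\]
The free evolution is a contraction for this norm, and multiplication by $e^{ip\cdot x}$ has norm at most $e^{\varepsilon N|p|}$. Normalize $\|g\|=1$, and let $p_*$ attain the supremum. We claim that a small potential achieves, at some time $\ell\in[0,1]$,
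\begin{equation}\label{SEED}
|u_0(\ell)|\ge\tfrac1{64},\qquad\|u(\ell)\|\le2.
\end{equation}

If $p_*=0$, take $\ell=0$. Otherwise let $\ell=(8N|p_*|^2)^{-1}$. Fix once and for all $\psi\in C_c^\infty(0,1)$ with $\psi\ge0$ and $\int\psi=1$, and put $\psi_\ell(t)=\ell^{-1}\psi(t/\ell)$. On $[0,\ell]$ take $\beta=0$ and
\[
c(t,x)=\tfrac18\,e^{-\varepsilon N|p_*|}\,\psi_\ell(t)\cos(p_*\cdot x+\vartheta),
\]
with a phase $\vartheta$ to be chosen. Since $|p_*|\ge1$,
\begin{equation}\label{B1}
\|c\|_{C^m}\le C_m(N|p_*|^2)^{m+1}e^{-\varepsilon N|p_*|}\le C_m'e^{-\varepsilon N/2}.
\end{equation}

Multiplication by $c(t)$ has norm at most $\psi_\ell(t)/8$. The $j$th term of the Duhamel series for $u(\ell)$ thus has norm at most $8^{-j}/j!$. This gives $\|u(\ell)\|\le2$, and the terms with $j\ge2$ contribute at most $1/64$.

The terms $j=0,1$ contribute to $u_0(\ell)$ an expression $d_0+\frac1{16}(d_+e^{-i\vartheta}+d_-e^{i\vartheta})$. Here $d_0,d_\pm$ do not depend on $\vartheta$, and
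\[
d_+=e^{-\varepsilon N|p_*|}g_{p_*}\int_0^\ell\psi_\ell(t)\exp\Big(-N\int_0^t\omega_{p_*}^2-N\alpha^2(\ell-t)\Big)dt.
\]
On $[0,1]$, both $\alpha$ and $|\omega_{p_*}|$ are at most $2|p_*|$. Hence $|d_+|\ge e^{-1/2}\ge1/2$. The maximum modulus of a trigonometric polynomial is at least the modulus of each coefficient. For some $\vartheta$, the expression therefore has modulus at least $1/32$. This proves \eqref{SEED}.

After time $\ell$, let the solution evolve freely. Write it as $E_0(1+r)$, where $E_0$ is its component of index $0$. By \eqref{GAP} and \eqref{SEED}, the Fourier coefficients of $r$ satisfy
\[
|r_p(t)|\le128\,e^{\varepsilon N|p|-2\varepsilon N|p|^2}\le128\,e^{-\varepsilon N|p|^2},\qquad t\in[2,3],\quad p\ne0.
\]
Derivatives of order $m$ cost at most a factor $C_m(N|p|^2)^m$. Summing over $p$,
\begin{equation}\label{REST}
\|r\|_{C^m([2,3]\times\T^2)}\le C_me^{-\varepsilon N/2}.
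\end{equation}

\medskip
\noindent\textbf{Step 2. Switching a dominated solution on or off.}
Let $J\subset[0,5]$ be a compact interval. Let $E$ be a wave with $Y_tE=i\omega E$, and let $r$ be periodic in space and such that $Er$ is free. Assume that on $J$
\begin{equation}\label{DOM}
\omega\ge\tfrac1{64},\qquad|r|+|Y_tr|\le\tfrac1{256}.
\end{equation}
Let $\chi:J\to[0,1]$ be smooth and constant near each endpoint. The function $u=E(1+\chi r)$ does not vanish, and
\[
\varrho:=\frac{\partial_tu-NY_t^2u}{u}=\frac{\chi'r}{1+\chi r},\qquad\sigma:=\frac{Y_tu}{u}=i\omega+\frac{\chi Y_tr}{1+\chi r}.
\]
By \eqref{DOM}, $\im\sigma\ge1/128$. So $u$ solves \eqref{CONTROL} on $J$ with the real periodic coefficients
\begin{equation}\label{COEF}
\beta=\frac{\im\varrho}{\im\sigma},\qquad c=\re\varrho-\beta\re\sigma,
\end{equation}
which vanish near the endpoints of $J$. All denominators are bounded away from zero, and $\varrho$ contains the factor $r$. Leibniz's rule gives integers $M_m$ such that, on $J\times\T^2$,
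\begin{equation}\label{B2}
\|\beta\|_{C^m}+\|c\|_{C^m}\le C_m\|r\|_{C^m}\big(1+\|\chi\|_{C^{m+1}}+\|\omega\|_{C^m}+\|r\|_{C^{m+1}}\big)^{M_m}.
\end{equation}

Apply this on $[2,3]$ to $E_0$ and $r$ from Step 1, with a fixed $\chi$ going from $1$ to $0$. Here $\omega=\alpha$, and \eqref{DOM} follows from \eqref{REST} for large $N$. The coefficients have $C^m$ norms at most $C_me^{-\varepsilon N/2}$. Near $t=3$ the solution is exactly $E_0$.

\medskip
\noindent\textbf{Step 3. Extinction of a wave.}
For $j\ge1$ take the index $p_j=(4^j,\,2^j-5\cdot4^j)$, and abbreviate $\omega_{p_j}$ to $\omega_j$. Then $\omega_0=\alpha$ and
\[
\omega_j(t)=4^j(t-t_j),\qquad t_j=5-2^{-j}-\alpha4^{-j},\qquad j\ge1.
\]
The $t_j$ increase to $5$, and $t_{j+1}-t_j\ge2^{-j-1}$. For $j\ge0$, choose inductively a wave $E_{j+1}$ of index $p_{j+1}$ with
\[
|E_{j+1}(t_{j+1})|=|E_j(t_{j+1})|=:a_{j+1}.
\]
Set $\delta_j=2^{-j-7}$ and $J_j=[t_{j+1}-\delta_j,t_{j+1}+\delta_j]$. These intervals are disjoint and lie in $(4,5)$. Their outer quarters are
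\[
J_j^-=[t_{j+1}-\delta_j,\,t_{j+1}-\delta_j/2],\qquad J_j^+=[t_{j+1}+\delta_j/2,\,t_{j+1}+\delta_j].
\]
For every $j\ge0$,
\begin{equation}\label{FREQ}
\omega_j\ge2^{j-4}\ \text{ and }\ |\omega_{j+1}|\le2^{j-5}\ \text{ on }J_j,\qquad\omega_{j+1}\ge2^{j-6}\ \text{ on }J_j^+.
\end{equation}
Now $\log|E_{j+1}/E_j|(t)=N\int_{t_{j+1}}^t(\omega_j^2-\omega_{j+1}^2)$, and the integrand is at least $3\cdot4^{j-5}$ on $J_j$. Hence
\begin{equation}\label{RATIO}
|E_{j+1}/E_j|\le e^{-2^{j-17}N}\ \text{ on }J_j^-,\qquad|E_j/E_{j+1}|\le e^{-2^{j-17}N}\ \text{ on }J_j^+.
\end{equation}
Derivatives of order $m$ of these waves and ratios cost at most a factor $C_m(N16^j)^m$.

Continue the solution as follows. It equals $E_j$ when it enters $J_j$, and on $J_j$ it is
\[
u=\begin{cases}
E_j+\chi_j^-E_{j+1}&\text{on }J_j^-,\\
E_j+E_{j+1}&\text{between }J_j^-\text{ and }J_j^+,\\
\chi_j^+E_j+E_{j+1}&\text{on }J_j^+.
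\end{cases}
\]
It then equals $E_{j+1}$ until it enters $J_{j+1}$. The cutoff $\chi_j^-$ goes from $0$ to $1$, and $\chi_j^+$ goes from $1$ to $0$. Both are constant near the endpoints and have $C^m$ norms at most $C_m2^{jm}$.

Outside the intervals $J_j^\pm$ this function is free, and we set $\beta=c=0$. On $J_j^-$ we apply Step 2 with $E=E_j$ and $r=E_{j+1}/E_j$. On $J_j^+$ we apply it with $E=E_{j+1}$ and $r=E_j/E_{j+1}$. By \eqref{FREQ} and \eqref{RATIO}, condition \eqref{DOM} holds for all $j$ once $N$ exceeds an absolute constant. By \eqref{B2}, there are integers $M_m'$ such that on $J_j$
\begin{equation}\label{B3}
\|\beta\|_{C^m}+\|c\|_{C^m}\le C_m(N16^j)^{M_m'}e^{-2^{j-17}N}\le C_m'e^{-2^{j-18}N}.
\end{equation}
All derivatives of $\beta$ and $c$ thus tend to zero as $t\uparrow5$, and both extend smoothly by zero to $t\ge5$.

The same is true of $u$. Indeed, for $j\ge1$,
\[
a_{j+1}=a_j\exp\big(-N16^j(t_{j+1}-t_j)^3/3\big)\le a_je^{-N2^j/24}.
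\]
The wave $E_{j+1}$ is used only from the left endpoint of $J_j$ on. At that time $|E_{j+1}|\le|E_j|\le a_j$, and afterwards $|E_{j+1}|$ decreases. Since $a_j$ tends to zero faster than any power of $16^{-j}$, $u$ and all its derivatives tend to zero as $t\uparrow5$.

Extended by zero, $u$ is a smooth solution of \eqref{CONTROL} with $u(0)=g$. The bounds of the lemma follow from \eqref{B1}, the end of Step 2 and \eqref{B3}, with $\kappa=2^{-18}$. \qed

\end{document}
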